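\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{conje}[main]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hGamma}{\widehat{\Gamma}}
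\newcommand{\iu}{\mathtt{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\crd}{\operatorname{crd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}

\title[The Gamma Conjecture and toric degenerations]{The Gamma Conjecture and toric degenerations: a jet-counting approach to periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute asymptotics of mirror periods by counting jet differentials. The Riemann--Roch theorem turns this count into the Gamma class, and a toric degeneration turns it into an integral over the positive real locus of the mirror. We deduce the mirror symmetric Gamma Conjecture, in its asymptotic form, for every Fano manifold with a $\Q$-Gorenstein toric degeneration and for its anticanonical Calabi--Yau hypersurfaces. There is no further restriction on the dimension or on the singularities of the toric fibre.
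\end{abstract}

\maketitle

\section{Introduction}

\subsection{Euler's integral as a count of jets}
\label{subsec:euler}

Let $x_0+x_1u+x_2u^2+\cdots$ be an arc in the affine line, and give $x_j$ weight $j$. The homogeneous polynomials of degree $p$ in the $x_j$ have generating series $1/\prod_{j=1}^p(1-q^j)$. If we allow negative powers of $x_0$, which amounts to looking at arcs in $\C^*$, this grows to $1/(q)_\infty$, where $(q)_\infty=\prod_{j\ge1}(1-q^j)$. So among the functions of degree $p$ on arcs in $\C^*$, the `proportion' which extend over the origin is
\[
\prod_{j>p}(1-q^j)\approx e^{-z},\qquad\text{where } q=e^{-\hbar},\quad z=q^p/\hbar,\quad 0<\hbar\ll1.
\]
Summing over $p$ recovers the character of the whole polynomial ring:
\[
\sum_{p\ge0}q^{p\delta}\prod_{j>p}(1-q^j)=\frac{(q)_\infty}{\prod_{j\ge0}(1-q^{\delta+j})}.
\]
When we multiply by $\hbar^{1-\delta}$ and let $\hbar\to+0$, this identity becomes
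\[
\int_0^\infty e^{-z}z^\delta\,\frac{dz}{z}=\Gamma(\delta).
\]
On the left is an integral over the positive real locus of $(\C^*,W=z)$, the mirror of the affine line. On the right is the equivariant integral of the Gamma class of the affine line.

The idea of this paper is to make the same count on a Fano manifold. The right-hand side generalizes by Riemann--Roch. We will show that the left-hand side generalizes whenever the manifold degenerates to a toric variety: the proportion is then $e^{-W}$, where $W$ counts discs.

\subsection{The Gamma class and mirror periods}

The \emph{Gamma class} of a complex manifold $Y$ whose tangent bundle has Chern roots $\delta_i$ is
\[
\hGamma_Y=\prod_i\Gamma(1+\delta_i)\in H^*(Y,\R).
\]
Its role in mirror symmetry goes back to Libgober \cite{Libgober} and Hosono \cite{Hosono}, and was developed by Iritani \cite{Iritani:integral} and by Katzarkov, Kontsevich and Pantev \cite{KKP}. For a Calabi--Yau manifold $(X,\omega)$ with mirror family $(Z_t,\Omega_t)$, the Gamma Conjecture as formulated by Abouzaid, Ganatra, Iritani and Sheridan \cite[Conjecture A]{AGIS} predicts that the cycle $C_t$ mirror to a sheaf $E$ satisfies
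\begin{equation}
\label{eq:CYconj}
\int_{C_t}\Omega_t=\int_Xt^{-\omega}\cdot\hGamma_X\cdot(2\pi\iu)^{\deg/2}\ch(E)+O(t^\epsilon).
\end{equation}

Now let $Y$ be a Fano manifold of dimension $n$, and write $c_1=c_1(Y)$. Its \emph{quantum period} is $\sum_{k\ge0}G_ks^k$, where $G_0=1$, $G_1=0$, and $G_k$ for $k\ge2$ is the sum of the Gromov--Witten invariants $\la[\mathrm{pt}]\psi^{k-2}\ra_{0,1,\beta}$ over $\beta$ with $c_1\cdot\beta=k$. Let $W$ be a Laurent polynomial in $n$ variables with nonnegative real coefficients, whose Newton polytope has the origin in its interior. We call $W$ a \emph{positive mirror} of $Y$ if
\begin{itemize}
\item[(i)] the constant term of $W^k$ is $k!\,G_k$ for all $k$, and
\item[(ii)] the polar dual of the Newton polytope has volume $\int_Yc_1^n/n!$.
\end{itemize}
Condition (i) is the notion of mirror used by Coates, Corti, Galkin, Golyshev and Kasprzyk \cite{CCGGK}. Condition (ii) is a normalization, needed because (i) is unaffected by pulling $W$ back along an isogeny. The following is the asymptotic form of the mirror symmetric Gamma Conjecture (see Iritani \cite[Sections 1 and 3]{Iritani:Fano}).

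\begin{conje}[Gamma Conjecture in the Fano case]
\label{conje:Fano}
If $W$ is a positive mirror of $Y$, then
\[
\int_{(\R_+)^n}e^{-sW(z)}\,\frac{dz_1\cdots dz_n}{z_1\cdots z_n}=\int_Ys^{-c_1}\cdot\hGamma_Y+O(s^\epsilon)\quad\text{as $s\to+0$, for some $\epsilon>0$.}
\]
\end{conje}

Formulae of this kind are known for toric manifolds and complete intersections in them (see Iritani \cite{Iritani:integral,Iritani:periods}), for del Pezzo surfaces (see Fang, Wang and Zhou \cite{FWZ}), and for flag varieties (see Chow \cite{Chow}). Tropical proofs for hypersurfaces in toric varieties were given in \cite{AGIS} and by Yamamoto \cite{Yamamoto}. These arguments start from an explicit description of the mirror. In a different setting, You \cite{You} obtains a version of the conjecture, including instanton corrections, in which the potential is a sum of theta functions defined by orbifold invariants of a normal crossings anticanonical divisor.

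\subsection{The Gamma Conjecture for manifolds with a toric degeneration}

By a \emph{toric degeneration} of $Y$ we mean a flat projective family $\cY$ over a smooth pointed curve with the following properties: the special fibre is a normal toric variety; the other fibres are smooth and deformation equivalent to $Y$; and $-K_\cY$ is $\Q$-Cartier and relatively ample. Every Fano manifold with a Laurent polynomial mirror is expected to have such a degeneration (see Coates, Kasprzyk, Pitton and Tveiten \cite{CKPT}). So this is the natural generality for Conjecture \ref{conje:Fano}, and it is the generality of our first main result.

\begin{main}[Gamma Conjecture for Fano manifolds with a toric degeneration]
\label{thm:Fano}
Let $Y$ be a Fano manifold with a toric degeneration. Then $Y$ has a positive mirror, and Conjecture \ref{conje:Fano} holds for every positive mirror of $Y$.
\end{main}

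The hypothesis holds, for instance, for smooth spherical Fano varieties (see Alexeev and Brion \cite{AB}) and for moduli spaces of rank two bundles on a curve with fixed determinant of odd degree (see Belmans, Galkin and Mukhopadhyay \cite{BGM}).

Our second main result concerns a smooth anticanonical hypersurface $X\subset Y$, with $n\ge2$ and $\omega=c_1|_X$. Its mirror is a compactification of
\[
Z_t=\{tW(z)=1\}\subset(\C^*)^n,\qquad\Omega_t=\frac{d\log z_1\wedge\cdots\wedge d\log z_n}{d(tW)}\bigg|_{Z_t}.
\]
For small $t>0$ the positive real locus $C_t^+\subset Z_t$ is a sphere, which we orient so that $\Omega_t$ is positive on it. For $\nu\in\Z$, let $C_t^{(\nu)}$ be its parallel transport as $\arg t$ increases by $2\pi\nu$. As in \cite{AGIS}, this cycle is expected to be mirror to $K_Y^{\nu}|_X$.

\begin{main}[Gamma Conjecture for anticanonical hypersurfaces]
\label{thm:CY}
Let $Y$ be a Fano manifold with a toric degeneration, and let $W$ be any positive mirror of $Y$. Then
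\[
\int_{C_t^{(\nu)}}\Omega_t=\int_Xt^{-\omega}\cdot\hGamma_X\cdot e^{-2\pi\iu\nu\omega}+O(t^\epsilon)\quad\text{as $t\to+0$, for some $\epsilon>0$.}
\]
\end{main}

This is \eqref{eq:CYconj} for $E=K_Y^\nu|_X$.

\begin{rmk}
(a) We treat only the anticanonical K\"ahler class. For a toric ambient space, \cite{AGIS} allows any ambient K\"ahler class.

(b) There is a finer form of Conjecture \ref{conje:Fano}, which identifies the error term by means of the $J$-function \cite[Section 3]{Iritani:Fano}. We do not prove it in general. It does follow from Theorem \ref{thm:Fano} when the even Betti numbers of $Y$ are all one; see Proposition \ref{prop:exact}.
\end{rmk}

\subsection{Proofs of Theorems \ref{thm:Fano} and \ref{thm:CY}}

Fix a toric degeneration. Chern numbers and Gromov--Witten invariants are deformation invariant, so we may let $Y$ denote its generic fibre. In Section \ref{sec:discs} we define integers $n_v\ge0$, which count algebraic analogues of discs of Maslov index two with boundary class $v$. We set
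\begin{equation}
\label{eq:W}
W_\cY(z)=\sum_{v\ne0}n_vz^v.
\end{equation}

\begin{thm}
\label{thm:mirror}
The Laurent polynomial $W_\cY$ is a positive mirror of $Y$.
\end{thm}

For holomorphic discs, the corresponding statement comes from work of Galkin and Mikhalkin \cite{GM} and Tonkonog \cite{Tonkonog}; see also Mandel \cite{Mandel} and Johnston \cite{Johnston}. We give a proof because we need it for our own definition of $n_v$.

Let $E_w$ be the bundle of jet differentials of weight $w$ on $Y$, introduced by Green and Griffiths \cite{GG}. Its sections are the functions on arcs $\varphi(u)$ that have weight $w$ under $u\mapsto\lambda u$. We fix a sufficiently divisible integer $r$ and work in the limit $\hbar\to+0$, with
\begin{equation}
\label{eq:regime}
q=e^{-\hbar},\qquad d\in r\Z,\qquad(\log\hbar)^2\le d\hbar\le2(\log\hbar)^2,\qquad s=q^d/\hbar.
\end{equation}
Note that $s\to+0$, and that $q^{\epsilon d}$ decays faster than any power of $\hbar$ for each $\epsilon>0$. The quantity that we compute in two ways is
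\[
H(d,\hbar)=\hbar^n(q)_\infty^n\sum_{w\ge0}q^w\dim H^0\left(Y,E_w\otimes K_Y^{-d}\right).
\]

\begin{thm}
\label{thm:count}
In the limit \eqref{eq:regime}, we have
\[
H(d,\hbar)=\int_{(\R_+)^n}e^{-sW_\cY(z)}\,\frac{dz_1\cdots dz_n}{z_1\cdots z_n}+o(1).
\]
\end{thm}

\begin{thm}
\label{thm:RR}
In the limit \eqref{eq:regime}, we have $H(d,\hbar)=\int_Ys^{-c_1}\cdot\hGamma_Y+o(1)$.
\end{thm}

These give Conjecture \ref{conje:Fano} for $W_\cY$, because the integral is a polynomial in $\log s$ up to an error $O(s^\epsilon)$. A stationary phase argument shows that all positive mirrors have the same integral, which proves Theorem \ref{thm:Fano}. Theorem \ref{thm:CY} then follows by a Laplace transform, as in \cite{Iritani:periods,Iritani:Fano}.

\begin{rmk}
The idea that the Gamma class comes from a space of loops or discs originates with Givental \cite{Givental:homological}; see also Gerasimov, Lebedev and Oblezin \cite{GLO} and Galkin and Iritani \cite{GI}. Milanov and Roquefeuil \cite{MR} study a $q$-Gamma class and $q$-oscillatory integrals for toric manifolds. Dumanski, Feigin, Makedonskyi and Makhlin \cite{DFMM} compute characters of toric arc spaces using symmetric functions. Theorem \ref{thm:RR} is a short calculation in this circle of ideas. The substance of this paper is Theorem \ref{thm:count}.
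\end{rmk}

\subsection{Plan}

Section \ref{sec:discussion} is an informal account of the argument, and the proofs do not depend on it. We define discs in Section \ref{sec:discs} and prove Theorem \ref{thm:mirror} in Section \ref{sec:mirror}. Section \ref{sec:estimate} contains the main estimate, which we use in Section \ref{sec:count} to prove Theorem \ref{thm:count}. We prove Theorem \ref{thm:RR} in Section \ref{sec:RR}, and deduce the main theorems in Section \ref{sec:periods}.

The letters $C$ and $c$ in estimates denote positive constants, which may change from line to line. They never depend on $\hbar$, $d$ or $w$.

\section{Discussion and examples}
\label{sec:discussion}

\subsection{Toric manifolds}

Suppose that $Y$ is toric. A jet differential on the open torus is a sum of terms $x^mf$, where $f$ is a polynomial in the derivatives of $\log x$. Let $v$ generate a ray of the fan. The discs $u^v\gamma(u)$, where $\gamma$ is an arc in the torus, cross the corresponding divisor transversally. So $x^mf$ has a pole of order at most $d$ along that divisor exactly when it has a pole of order at most $d$ along these discs. By Section \ref{subsec:euler}, the proportion of $f$ for which this holds is about $\exp(-q^{d+\la m,v\ra}/\hbar)$.

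If the conditions for different $v$ behave like independent events, the proportion satisfying all of them is $\exp(-sW(q^m))$, where $W=\sum_vz^v$. The sum over $m$ is then a Riemann sum for the integral in Theorem \ref{thm:count}. Thus the positive real locus of the mirror appears as the space of characters of the torus. This agrees with the Strominger--Yau--Zaslow picture, in which it is a section of the dual torus fibration.

\subsection{A singular fibre}

Consider the smoothing $x_1x_2=x_3^2+\varpi$ of an $A_1$ singularity, with anticanonical divisor $\{x_3=0\}$. On a disc with $x_3=u$, the function $x_1x_2=u^2+\varpi$ has two zeros near the origin. We can give none, one or both of them to $x_1$, in $1$, $2$ and $1$ ways respectively. So this chart contributes $z_2(z_1^{-1}+2+z_1)$ to $W$.

The two discs of the middle type have $x_1=u+\alpha$ with $\alpha^2+\varpi=0$. At $\varpi=0$ they merge into one disc over $\C[\alpha]/(\alpha^2)$. A jet differential which comes from the generic fibre must be regular along this thickened disc, and this is how the special fibre remembers the coefficient $2$. In \cite[Section 2.2]{AGIS} the local period of $z_1^{-1}+a+z_1$ is computed for all $a$, and is observed to equal $-\chi(T^*S^2)\zeta(2)$ at $a=2$. Theorem \ref{thm:Fano} shows that this is an instance of a general phenomenon.

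In higher dimensions one knows neither the face polynomials of $W$ nor their local periods, so a tropical decomposition does not evaluate the integral. We prove two inequalities instead. For the upper bound, we show that \emph{any} thickened disc of length $n_v$ cuts down the proportion as much as $n_v$ independent discs would. For the lower bound, we observe that the polar parts of jet differentials satisfy conditions of the same kind, because a disc can pass through the boundary twice. An upper bound on the number of polar parts is a lower bound on the number of jet differentials without poles.

\subsection{Threefolds}

If $n=4$, then $X$ is a Calabi--Yau threefold and Theorem \ref{thm:CY} reads
\[
\int_{C_t^+}\Omega_t=\frac{(-\log t)^3}{6}\int_X\omega^3-\zeta(2)(-\log t)\int_X\omega\cdot c_2(X)-\zeta(3)\chi(X)+O(t^\epsilon).
\]
In particular, the Euler number of $X$ can be read off from any positive mirror of $Y$.

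\section{Discs in a toric degeneration}
\label{sec:discs}

\subsection{Setup}

We base change $\cY$ to $\cO=\C[[\varpi]]$, where $\varpi$ is a local parameter on the curve. Let $Y_0$ be the special fibre, $T=\Spec\C[M]$ its torus, and $N=M^\vee$. The primitive generators of the rays of its fan are the vertices of a polytope $\nabla\subset N_\R$, whose polar dual is
\[
\Delta=\{m\in M_\R:\la m,v\ra\ge-1\text{ for all }v\in\nabla\}.
\]
Since $Y_0$ is klt, so is $\cY$, and $\cO_\cY(-K_\cY)$ is Cohen--Macaulay (see Koll\'ar and Mori \cite[Theorem 5.50 and Corollary 5.25]{KM}). Hence this sheaf restricts to $\cO_{Y_0}(-K_{Y_0})$. Nef $\Q$-Cartier divisors on $Y_0$ have no higher cohomology (see Cox, Little and Schenck \cite[Theorem 9.2.3]{CLS}), so the toric boundary lifts to a divisor $D\in|-K_\cY|$.

Choose $r$ so that $rD$ is Cartier, its section ring is generated in degree one, and $r\Delta$ contains a basis $m_1,\dots,m_n$ of $M$. Let $\cC$ be the spectrum of the section ring. Lift the monomials to sections $\sigma_m$, for $m\in r\Delta\cap M$, in such a way that $\sigma_0$ has divisor $rD$. The functions $x_i=\sigma_{m_i}/\sigma_0$ identify the $\varpi$-adic completion of the coordinate ring of $\cY\setminus D$ with $\C[M][[\varpi]]$.

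\subsection{Discs with a given positive part}

Let $\Lambda$ be an $\cO$-algebra in which $\varpi$ is nilpotent. Let $Q\in\Lambda[u]$ be monic of positive degree, let $\Lambda_Q$ be the $Q$-adic completion of $\Lambda[u]$, and let $\gamma=(\gamma_1,\dots,\gamma_n)\in T(\Lambda_Q)$. A \emph{disc} with divisor $Q$ and \emph{positive part} $\gamma$, over a $\Lambda$-algebra $\Lambda'$, is a point $\sigma\in\cC(\Lambda'_Q)$ such that, locally on $\Spec\Lambda'$,
\[
\sigma_0=Q^r,\qquad\sigma_{m_i}=\gamma_iP_i,
\]
where each $P_i\in\Lambda'[u]$ is a monic divisor of a power of $Q$. Prescribing $\gamma$ plays the role of a Lagrangian boundary condition. The use of Weierstrass factors to obtain a finite model follows Drinfeld \cite{Drinfeld}.

\begin{lem}
\label{lem:finite}
Discs with divisor $Q$ and positive part $\gamma$ are represented by a finite $\Lambda$-algebra $\cA(Q,\gamma)$.
\end{lem}
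\begin{proof}
Suppose that $\varpi^j=0$ in $\Lambda$. As the origin is interior to $\Delta$, there is an integer $k$ with $\sigma_0^k\in(\sigma_m,\varpi)$ for all $m$. So $P_i$ divides $Q^{rkj}$ in $\Lambda'_Q$. It also does so in $\Lambda'[u]$, because $\Lambda'[u]/(P_i)=\Lambda'_Q/(P_i)$. The $n$-tuples of monic divisors of $Q^{rkj}$ form a finite $\Lambda$-scheme. Such a tuple gives units $x_i=\gamma_iP_i/Q^r$ of $\Lambda'_Q[1/Q]$, hence a point $x$ of $\cY\setminus D$, hence elements $\sigma_m=Q^r\cdot(\sigma_m/\sigma_0)(x)$. It comes from a disc exactly when the polar parts of these elements vanish, which is a closed condition.
\end{proof}

If $\Lambda=R[[\varpi]]$, we define $\cA(Q,\gamma)$ as the limit of these algebras over the rings $\Lambda/\varpi^j$. It is finite over $\Lambda$ by Nakayama's lemma, and its formation commutes with base change to a Noetherian ring of the same form.

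Suppose that $Q=\prod_l(u-a_l)$, where the differences of the $a_l$ are units. Then $P_i=\prod_lP_{i,l}$, where $P_{i,l}$ is a power of $u-a_l$ modulo $\varpi$ and nilpotents. We define $v_l\in N$ by $\deg P_{i,l}=r+\la m_i,v_l\ra$, and call $(v_l)$ the \emph{type} of the disc. At a geometric point with $\varpi=0$, the section $\sigma_m$ vanishes to order $r+\la m,v_l\ra$ at $a_l$. Hence $v_l\in\nabla\cap N$. The algebra $\cA(Q,\gamma)$ is a product of factors indexed by the types.

\subsection{Discs which meet the boundary once}
\label{subsec:one}

The ring of functions on arcs $\gamma(u)=x\cdot\exp g(u)$ in $T$, where $g(u)=\sum_{j\ge1}g_ju^j$ and $g_j\in N_\C$, is
\[
\cF=\C[M]\otimes\C[g],\qquad\C[g]=\C[g_1,g_2,\dots].
\]
Here each $g_j$ stands for $n$ variables of weight $j$, and $\C[M]$ has weight zero. The \emph{exponents} of $f\in\cF$ are the $m\in M$ for which $x^m$ occurs in $f$.

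Take $\Lambda=\cF[[\varpi]]$, $Q=u$ and the universal $\gamma$. Let $\cA_v$ be the factor of $\cA(u,\gamma)$ of type $v\in\nabla\cap N$. It is generated by the non-leading coefficients of the $P_i$, which we denote collectively by $\alpha$. We define
\[
n_v=\text{the rank of $\cA_v$ over the domain }\cF[[\varpi]].
\]
These are the coefficients in \eqref{eq:W}.

Modulo $\varpi$, the equations on $\alpha$ do not involve $\gamma$. So $\cA_v/\varpi=\cF\otimes B_v$ for a local Artinian $\C$-algebra $B_v$, over which we can write
\[
(P_1/u^r,\dots,P_n/u^r)=u^v\exp\eta(u),\qquad\eta(u)=\sum_{p\ge1}\eta_pu^{-p}.
\]
The sum is finite, and the coordinates of the $\eta_p\in N\otimes B_v$ are nilpotent generators of $B_v$. If $m$ is a vertex of $r\Delta$ with $\la m,v\ra=-r$, then $\sigma_m$ is a unit, and it equals $\gamma^m\exp\la m,\eta\ra$ modulo $\varpi$. Therefore
\begin{equation}
\label{eq:facet}
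\la m,\eta\ra=0\quad\text{for such $m$.}
\end{equation}

The action $\sigma(u)\mapsto\lambda^{-r}\sigma(\lambda u)$ defines a grading on each $\cA_v/\varpi^j$, which we call the \emph{$v$-weight}. The $v$-weights of $x^m$, $g_j$ and $\eta_p$ are $\la m,v\ra$, $j$ and $-p$ respectively, and those of the $\alpha$ are negative.

The localization of $\cF[[\varpi]]$ at $(\varpi)$ is a discrete valuation ring, over which $\cA_v$ modulo torsion is free. We choose a basis $e_1,\dots,e_{n_v}$ of monomials in $\alpha$, adapted to the powers of the maximal ideal modulo $\varpi$. There is then an element $\delta_v\in\cF[[\varpi]]$, nonzero modulo $\varpi$, such that $\delta_v\cA_v$ lies in the span of the $e_j$ modulo elements killed by a fixed power of $\varpi$. This amounts to finitely many linear relations between monomials. Taking homogeneous components of them, we may assume that $\delta_v$ is homogeneous. The algebra
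\[
\bar\cA_v=\cA_v[1/\delta_v]\big/(\text{$\varpi$-power torsion})
\]
is free on the $e_j$ over $\cF[[\varpi]][1/\delta_v]$, and in it we have
\begin{equation}
\label{eq:triangular}
\alpha\cdot e_j\in\operatorname{span}(e_{j+1},\dots,e_{n_v})\mod\varpi.
\end{equation}
Taking coordinates in this basis and multiplying by $\delta_v$ defines a map $\crd\colon\cA_v\to\cF[[\varpi]]^{n_v}$. Each of its components shifts the $v$-weight by a constant.

For a vertex $v$ of $\nabla$, let $U_v\cong\bA^1\times(\C^*)^{n-1}$ be the corresponding toric chart of $Y_0$.

\begin{lem}
\label{lem:vertex}
If $v$ is a vertex of $\nabla$, then $\cA_v=\cF[[\varpi]]$. In particular $n_v=1$, and we take $e_1=\delta_v=1$.
\end{lem}
\begin{proof}
The family $\cY$ is smooth along $U_v$. Lift the toric coordinates of $U_v$ to the formal completion of $\cY$, so that the first is an equation for $D$. In these coordinates, the discs of type $v$ with divisor $u$ and arbitrary positive part are the arcs $(u\gamma'_1,\gamma'_2,\dots,\gamma'_n)$, where the $\gamma_i'$ are arbitrary units. Weierstrass preparation gives the positive part as a function of $\gamma'$. This function is an isomorphism modulo $\varpi$, so it is an isomorphism.
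\end{proof}

\subsection{Gluing}

Let $\Bbbk\supset\C$ be a field, let $a_1,\dots,a_k\in\Bbbk$ be distinct, and let $Q=\prod_l(u-a_l)$. Fix a positive part $\gamma$ over $\Bbbk[[\varpi]]$ and a type $(v_1,\dots,v_k)$. Let $\gamma^{(l)}\in(\Spec\cF)(\Bbbk)$ be the Taylor series at $a_l$ of $\gamma\cdot\prod_{l'\ne l}(u-a_{l'})^{v_{l'}}$, reduced modulo $\varpi$. Let $\cB$ be the factor of $\cA(Q,\gamma)$ of the given type, modulo torsion.

\begin{lem}
\label{lem:glue}
Suppose that $\delta_{v_l}(\gamma^{(l)})\ne0$ in $\Bbbk$ for every $l$. Then $\cB$ has rank $\prod_ln_{v_l}$.

If $k=2$, let $I_j\subset\cB/\varpi$ be the ideal generated by the monomials $e_j,\dots,e_{n_{v_1}}$ at the point $a_1$. Then the $\alpha$ at $a_1$ act by zero on $I_j/I_{j+1}$, and $I_j/I_{j+1}$ is freely generated by $e_j$ over the fibre of $\bar\cA_{v_2}/\varpi$ at $\gamma^{(2)}$.
\end{lem}
\begin{proof}
Let $\alpha_l$ denote the non-leading coefficients of the $P_{i,l}$. Put $R=\Bbbk[[\varpi,\alpha_1,\dots,\alpha_k]]$, and let $R_l\subset R$ be obtained by omitting $\alpha_l$. Given polynomials $P_{i,l}$ define a disc exactly when they do so near each $a_l$. Near $a_l$ we must have a disc with divisor $u-a_l$ and with positive part
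\[
\gamma_i\prod_{l'\ne l}\frac{P_{i,l'}}{(u-a_{l'})^r},
\]
which is defined over $R_l$. So our factor of $\cA(Q,\gamma)$ is the tensor product over $R$ of its quotients $\cA_{v_l}\otimes R_l$. By hypothesis $\delta_{v_l}$ becomes a unit in $R_l$. Hence, up to $\varpi$-power torsion, we may replace these quotients by $\cB_l=\bar\cA_{v_l}\otimes R_l$, which are free over $R_l$.

By \eqref{eq:triangular}, $\cB_l/\varpi$ has a filtration with $n_{v_l}$ quotients, each equal to $R/(\varpi,\alpha_l)$. These modules, for different $l$, are Tor-independent over $R/\varpi$. So the derived tensor product of the $\cB_l/\varpi$ is concentrated in degree zero and has dimension $\prod_ln_{v_l}$. As $\varpi$ is a nonzerodivisor on each $\cB_l$, it follows that the tensor product of the $\cB_l$ is torsion-free. It therefore equals $\cB$, and has the stated rank. For the last assertion, tensor the filtration of $\cB_1/\varpi$ with $\cB_2/\varpi$.
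\end{proof}

\section{Proof of Theorem \ref{thm:mirror}}
\label{sec:mirror}

By Lemma \ref{lem:vertex} the Newton polytope of $W_\cY$ is $\nabla$. Condition (ii) follows, since $\int_Yc_1^n=(-K_{Y_0})^n=n!\vol(\Delta)$. To prove (i), we show that both sides count the same rational curves.

\subsection{Rational curves through a generic point}

Fix $k\ge1$. Let $\Bbbk$ be the field generated over $\C$ by independent variables $x_1,\dots,x_n$, $a_1,\dots,a_k$ and the coefficients of polynomials $h_1(u),\dots,h_n(u)$ of large degree. Let $o\in\cC(\Bbbk[[\varpi]])$ be the point with $\sigma_0=1$ and torus coordinates $x$. Its image in $Y$, also written $o$, is the generic point.

Let $\cQ$ be the $\Bbbk[[\varpi]]$-scheme of pairs $(Q,\sigma)$, where $Q$ is monic of degree $k$ and $\sigma\colon\bA^1\to\cC$ is a polynomial map with
\[
\sigma_0=Q^r,\qquad\sigma=o\cdot u^{rk}+\text{lower terms}.
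\]
Over a ring in which $\varpi$ is nilpotent, these are exactly the discs with divisor $Q$, constant positive part $x$ and $\deg P_i=rk$. Indeed, for such a disc $\sigma_m$ lies in $\Lambda[u,1/Q]\cap\Lambda_Q=\Lambda[u]$, and $\sigma/Q^r$ takes the value $o$ at infinity. By Lemma \ref{lem:finite}, the fibre of $\cQ$ over $\varpi=0$, $Q=u^k$ is finite. Rescaling $u$ gives the coordinates of $\cQ$ positive weights. So the projection $\cQ\to\bA^k$ to the coefficients of $Q$ is finite, by the graded Nakayama lemma.

From now on $Q=\prod_l(u-a_l)$. Let $N_k$ be the number of geometric points of $\cQ[1/\varpi]$ over $Q$ for which $\sigma$ avoids the vertex of $\cC$. These are the maps $\varphi\colon\bP^1\to Y$ with $\varphi(\infty)=o$ and $\varphi^*D=\sum_la_l$. Rational curves through the generic point are free, so maps with $\varphi(\infty)=o$ are unobstructed. As the $a_l$ are generic, our $N_k$ points are reduced.

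\begin{lem}
\label{lem:GW}
We have $N_k=k!\,G_k$.
\end{lem}
\begin{proof}
Consider the space of genus zero stable maps to $Y\times\bP^1$, of anticanonical degree $k$ in $Y$ and degree one in $\bP^1$, which have no bubble over $\infty$ and take the value $o$ there. It has virtual dimension $k$. Givental's contraction to polynomial maps \cite{Givental:equivariant}, followed by $\cQ\to\bA^k$, is a proper $\C^*$-equivariant map from (the reduction of) this space to $\bA^k$.

We compute its virtual degree by localization (see Graber and Pandharipande \cite{GP}). Let $\lambda$ be the weight of $T_0\bP^1$. A fixed map has all its degree in a bubble over $0$ through $o$, so the equivariant integral of $1$ is
\[
\sum_{c_1\cdot\beta=k}\Big\la\frac{[\mathrm{pt}]}{\lambda(\lambda-\psi)}\Big\ra_{0,1,\beta}=G_k\lambda^{-k}.
\]
The weights of $\bA^k$ are $\lambda,2\lambda,\dots,k\lambda$. So the degree is $k!\,G_k$.

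It remains to see that no stable map over $Q$ has a bubble. A bubble would lie over some $a_l$ and have degree one. Free curves have degree at least two, so the curves of degree one sweep out a closed subset $Y'\subset Y$ which misses $o$. The main component $\varphi'$ is one of finitely many maps determined by $o$ and a subset of the other $a_{l'}$. Then $a_l$, being independent of these, does not lie in the finite set $\varphi'^{-1}(Y')$. This is a contradiction.
\end{proof}

\subsection{Comparison with discs}

The fibre of $\cQ$ over $Q$ is the spectrum of the product of the factors of $\cA(Q,x)$ with $\sum_lv_l=0$.

We claim that a point of its generic fibre meets the vertex of $\cC$ exactly when some $v_l$ is zero. If it meets the vertex, it does so at some $a_l$. The order of vanishing there is $r$, because $\sigma_0$ is the $r$th power of an equation for $D$. So every $\sigma_m$ is divisible by $(u-a_l)^r$, which forces $v_l=0$. Conversely, $\cA_0$ is generated by finitely many monomials over a ring whose $0$-weights are nonnegative. So its elements $\alpha$, which have negative weight, are nilpotent. Hence $v_l=0$ implies $P_{i,l}=(u-a_l)^r$, and $\sigma$ is divisible by $(u-a_l)^r$. This proves the claim.

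By Lemma \ref{lem:GW}, it now suffices to show that each type with $\sum_lv_l=0$ and all $v_l\ne0$ contributes $\prod_ln_{v_l}$ points. The constant positive part need not satisfy the hypothesis of Lemma \ref{lem:glue}, so we deform it to
\[
\gamma_i=x_i(1+\varepsilon h_i(u))\qquad\text{over }\Bbbk[[\varepsilon,\varpi]].
\]
The $h_i$ are generic, so Lemma \ref{lem:glue} applies over $\Bbbk((\varepsilon))[[\varpi]]$, and our factor of $\cA(Q,\gamma)$ has rank $\prod_ln_{v_l}$. Its fibre at the prime $(\varepsilon)$ is reduced. If each point of this fibre lifts to all orders in $\varepsilon$, then the algebra is \'etale there, and the number of points equals the rank.

Let $\varphi$ be such a point, defined over a finite extension $L$ of $\Bbbk((\varpi))$. It meets $D$ transversally at smooth points, so $\cT=\varphi^*T_Y(-\log D)$ is a vector bundle of degree zero. Since $\varphi$ is a reduced point, $H^0(\cT(-\infty))=0$. Then $H^1(\cT(-\infty))=0$ by Riemann--Roch. The forms $d\log x_i$ trivialize $\cT$ near $\infty$, so the map
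\[
H^0(\bA^1,\cT)\to L((u^{-1}))^n\big/u^{-1}L[[u^{-1}]]^n
\]
is surjective. Maps $\bA^1\to Y$ which send the $a_l$ into $D$ deform without obstruction near $\varphi$. We can therefore construct, order by order in $\varepsilon$, a map $\varphi_\varepsilon\colon\bA^1\to Y$ over $L[\varepsilon]/(\varepsilon^j)$ with
\[
\varphi_\varepsilon^*D=\textstyle\sum_la_l,\qquad x_i\circ\varphi_\varepsilon=\gamma_i\cdot(1+O(u^{-1})).
\]
The polynomials $\sigma_m=Q^r\cdot(\sigma_m/\sigma_0)\circ\varphi_\varepsilon$ have integral coefficients modulo $\varepsilon$, because $\cQ\to\bA^k$ is finite. They have integral coefficients altogether once we replace $\varepsilon$ by a high power of $\varpi$ times $\varepsilon$. They then define a disc with positive part $\gamma$, and inverting $\varpi$ gives the required lift. This completes the proof of Theorem \ref{thm:mirror}.

\section{Regularity along thickened discs}
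\label{sec:estimate}

\subsection{The estimate}

Let $v\in\partial\nabla\cap N$, with $n_v>0$. Evaluating at $u=0$ on a disc which meets the boundary at $u=b$ defines a homomorphism
\[
\tau_v\colon\cF\to\cF\otimes B_v[b^{\pm1}],\qquad\tau_vf=f\big(\gamma(u)\,(u-b)^v\exp\eta(u-b)\big).
\]
For $f\in\cF[b^{\pm1}]$, let $f^\flat\in\cF((b))$ be the result of substituting $\gamma(u+b)$ for $\gamma(u)$. This substitution preserves the term of lowest order in $b$, so it is injective.

A \emph{test} of type $v$ is a linear map $\pi\colon\cF[b^{\pm1}]\otimes B_v\to\cF[b^{\pm1}]^{n_v}$ of rank $n_v$ whose kernel is an ideal. We say that $f\in\cF$ \emph{passes $\pi$ with order $p$} if $\pi^\flat(\tau_vf)$ has a pole of order at most $p$ at $b=0$. Replacing $\pi$ by another test with the same kernel changes $p$ by a bounded amount.

\begin{prop}
\label{prop:estimate}
Fix a set $S$ of types as above, a test $\pi_v$ for each $v\in S$, a vector $v_0\in N$ and a constant $C_0$. Assume \eqref{eq:regime}, and let $p_v\ge d$ be integers. Let $V=\bigoplus_wV_w\subset\cF$ be a subspace graded by $v_0$-weight, whose elements have exponents in $(d+C_0)\Delta$ and pass each $\pi_v$ with order $p_v+C_0$. Then
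\[
(q)_\infty^n\sum_wq^w\dim V_w\le\sum_{m\in(d+C_0)\Delta\cap M}q^{\la m,v_0\ra}\left(e^{-\Xi(m)}+C\hbar^{1/4}e^{-c\,\Xi(m)}\right),
\]
where $\Xi(m)=\hbar^{-1}\sum_{v\in S}n_vq^{p_v+\la m,v\ra}$, and the constants do not depend on $V$ or on the $p_v$.
\end{prop}

The rest of this section is devoted to the proof.

\subsection{Reduction to constant tests}

Suppose that we are given quotient algebras $A_v$ of $B_v$, of dimension $n_v$. Put
\[
\psi_v(\zeta)=v\log(1-\zeta)+\eta(1-\zeta)-\eta(1)\in N\otimes\zeta A_v[[\zeta]],
\]
and define $\bar\tau_v\colon\C[g]\to\C[g]\otimes A_v[y]$ by $\bar\tau_vf=f(g(u)+\psi_v(yu))$. This map preserves weights if $y$ has weight one. For $\vec p\in\Z^S$, we set
\[
V(\vec p)=\{f\in\C[g]:\deg_y\bar\tau_vf\le p_v\text{ for all }v\in S\},\qquad\rho(\vec p)=(q)_\infty^n\sum_wq^w\dim V(\vec p)_w.
\]
The function $\rho$ takes values in $[0,1]$ and is nondecreasing in each variable.

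\begin{lem}
\label{lem:constant}
There are quotients $A_v$, depending only on the tests, such that the left-hand side in Proposition \ref{prop:estimate} is at most
\[
\sum_{m\in(d+C_0)\Delta\cap M}q^{\la m,v_0\ra}\,\rho\big((p_v+\la m,v\ra+C)_{v\in S}\big).
\]
\end{lem}
\begin{proof}
We use the following observation three times. Let $\phi_\varepsilon$ be a family of automorphisms of a finite-dimensional subspace of $\cF$. Suppose that $f$ passes $\pi$ with order $p$ exactly when $\phi_\varepsilon f$ passes a test $\pi^\varepsilon$ with order $p$, and that $\phi_\varepsilon$ and $\pi^\varepsilon$ are Laurent polynomials in $\varepsilon$. After multiplying $\pi^\varepsilon$ on the left by a suitable matrix over $\cF[b,\varepsilon^{\pm1}]$, it becomes polynomial in $\varepsilon$ and has rank $n_v$ at $\varepsilon=0$. Its value $\pi^0$ there is a test, as being an ideal is a closed condition. If a subspace $V'$ passes $\pi$ with order $p$, then the limit of $\phi_\varepsilon V'$ in the Grassmannian passes $\pi^0$ with order $p$.

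First take $(\phi_\varepsilon f)(\gamma)=f(\varepsilon^\xi\gamma)$ for a generic $\xi\in N$, and apply this to each $V_w$. The Pl\"ucker coordinates of $\pi_v$ are Laurent polynomials in $x$, and the limit picks out the coefficient of one monomial. So we may assume that the tests do not involve $x$. The $x^m$-components of an element of $V$ then pass the tests separately. Enlarging $V$, we may assume that $V=\bigoplus_mx^mV^m$ with each $V^m\subset\C[g]$ graded.

Next take $(\phi_\varepsilon f)(g)=f(g+h/\varepsilon)$, where $h\in uN_\C[u]$ is a generic polynomial of large degree. This acts on $x^m\C[g]_{\le w}$. The test $\pi_v^\varepsilon$ is obtained by adding $h^{(j)}(b)/(j!\,\varepsilon)$ to $g_j$. In the limit, the Pl\"ucker coordinates are replaced by their parts of top degree in $g$, evaluated at $g_j=h^{(j)}(b)/j!$. For generic $h$ these are not all zero. So we may assume that the tests depend on $b$ alone.

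Finally take $(\phi_\varepsilon f)(\gamma)=f(\gamma(u/\varepsilon))$, again acting on $x^m\C[g]_{\le w}$. This changes the tests by rescaling $b$ and the $\eta_p$, keeping each $\eta_p/b^p$ fixed. The limiting kernels are invariant under this rescaling. They are therefore defined over $\C$ in terms of the generators $\eta_p/(-b)^p$, and give quotients $A_v$ of $B_v$. In these generators, with $y=1/b$, we have
\[
\tau_v(x^mf)=x^m(-b)^{\la m,v\ra}e^{\la m,\eta(1)\ra}\,\bar\tau_vf.
\]
We conclude that $\dim V^m_{\le w}\le\dim V((p_v+\la m,v\ra+C)_v)_{\le w}$ for every $w$. Multiplying by $(1-q)q^w$ and summing gives the lemma.
\end{proof}

\begin{lem}
\label{lem:crude}
For each $v\in S$ we have $\rho(\vec p)\le\exp(-q^{p_v+1}/\hbar)$. Lowering $p_v$ by one lowers $\rho(\vec p)$ by at most $n_vq^{p_v}$.
\end{lem}
\begin{proof}
Choose $\mu\in M_\Q$ with $\la\mu,v\ra=1$. As generators of $\C[g]$ we take the coefficients $\chi_j$ of $\exp\la\mu,g(u)\ra=1+\sum_j\chi_ju^j$, together with the $\la m,g_j\ra$ for $m\in v^\perp$. Modulo the maximal ideal of $A_v$, the map $\bar\tau_v$ fixes the latter and sends $\chi_j$ to $\chi_j-y\chi_{j-1}$, where $\chi_0=1$. So, after this reduction,
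\begin{equation}
\label{eq:degree}
\deg_y\bar\tau_vf=\text{the total degree of $f$ in the $\chi_j$.}
\end{equation}
Hence $\rho(\vec p)\le\prod_{j>p_v}(1-q^j)$ if $p_v\ge0$, and $\rho(\vec p)=0$ otherwise. This gives the first claim. For the second, the coefficient of $y^{p_v}$ in $\bar\tau_vf$ lies in $\C[g]\otimes A_v$, and its weight is $p_v$ less than that of $f$.
\end{proof}

\subsection{A vertex operator}

We now show that the second bound in Lemma \ref{lem:crude} is nearly attained, up to a factor of $\rho(\vec p)$. When $n=1$ and $A_v=\C$, this can be done with Bernstein's operator, which adds a row to a Schur function (see Macdonald \cite[Section I.5]{Macdonald}). We construct an analogue with coefficients in $A_v$.

In this subsection we assume that $S$ lies in one facet of $\nabla$, and we fix a vertex $v$ of the convex hull of $S$. By \eqref{eq:facet}, there is $\mu_0\in M_\Q$ with $\la\mu_0,\psi_{v'}(\zeta)\ra=\log(1-\zeta)$ for all $v'\in S$. There is also $\mu_1\in M$ which vanishes on $v$ and is positive on the rest of $S$. We write
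\[
\theta=1-y\zeta,\qquad\mathsf E_\mu=\exp\la\mu,g(\zeta)\ra.
\]

\begin{lem}
\label{lem:kernel}
There are $\mu\in M_\Q$ and series $\mathsf K_a\in\C[g][[\zeta]]$, linear in $a\in A_v$, with the following properties:
\begin{itemize}
\item[(a)] the coefficient of $\zeta^j$ in $\mathsf K_a$ has weight $j$;
\item[(b)] $\bar\tau_v\mathsf K_a-a\mathsf E_\mu/\theta$ has bounded degree in $y$;
\item[(c)] $\bar\tau_{v'}\mathsf K_a$ has bounded degree in $y$ for every $v'\in S\setminus\{v\}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\partial=\zeta\,d/d\zeta$, and let $\cR$ be the polynomial ring on the coordinates of $\partial^jg(\zeta)$ for $j\ge1$. Since $\partial\theta=\theta-1$, each $\bar\tau_{v'}$ maps $\cR$ to $\cR\otimes A_{v'}[\theta^{-1}]$. Put $\mathsf E=\mathsf E_{\mu_0}$ and $\kappa_0=\partial\mathsf E/\mathsf E$. Then $\bar\tau_v\mathsf E=\theta\mathsf E$, and $\bar\tau_v\kappa_0=\kappa_0+1-\theta^{-1}$ has inverse $-\theta+O(\theta^2)$. Let $\widehat\cR$ be the $\theta$-adic closure of $\bar\tau_v(\cR)[1/\bar\tau_v\kappa_0]$ in $(\cR\otimes A_v)((\theta))$. We claim that $\widehat\cR$ contains $A_v[\theta^{\pm1}]$.

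Let $\cR_0\subset\cR$ be generated by the $\partial^j\mathsf E/\mathsf E$. The element $\partial^{j+1}(\theta\mathsf E)/\partial(\theta\mathsf E)$ lies in $\widehat\cR\cap\cR_0[[\theta]]$, and its constant term is
\[
\frac{\big((\partial+1)^{j+1}-\partial^{j+1}\big)\mathsf E}{\mathsf E}=(j+1)\frac{\partial^j\mathsf E}{\mathsf E}+\text{lower derivatives}.
\]
So the closed subalgebra $\widehat\cR\cap\cR_0[[\theta]]$ surjects onto $\cR_0$. It also contains an element $-\theta+O(\theta^2)$, so it is all of $\cR_0[[\theta]]$. In particular $\theta$ lies in $\widehat\cR$, and so does $\theta^{-1}=\bar\tau_v\kappa_0\cdot(\theta\,\bar\tau_v\kappa_0)^{-1}$. For $m\in v^\perp$, it follows that $\widehat\cR$ contains
\[
\frac1{j!}\Big(\frac\theta{1-\theta}\Big)^j\,\bar\tau_v\Big(\zeta^j\frac{d^j}{d\zeta^j}\la m,g(\zeta)\ra\Big)=\sum_p\binom{j+p-1}{p-1}\la m,\eta_p\ra\theta^{-p}+O(\theta^j).
\]
The binomial coefficient is a polynomial of degree $p-1$ in $j$. Using consecutive values $j\ge j_0$, we can therefore solve for each $\la m,\eta_p\ra\theta^{-p}$ modulo $\theta^{j_0}$. Letting $j_0\to\infty$ shows that $\la m,\eta_p\ra\in\widehat\cR$. These elements generate $A_v$, because $\la\mu_0,\eta_p\ra=0$. The claim follows.

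Since $\eta$ is nilpotent, there is a bound $k$, independent of $\mu$, on the order of the pole of $\exp\la\mu,\eta(\theta)\ra$. By the claim, there are an integer $l$ and a linear map $\beta\mapsto\kappa_\beta$ from $\bigoplus_{j=1}^{k+1}A_v\theta^{-j}$ to $\cR$ such that
\[
\bar\tau_v\kappa_\beta=(-\bar\tau_v\kappa_0)^l\big(\beta+O(\theta^k)\big).
\]
Take $\mu=l\mu_0+l'\mu_1$, with the integer $l'$ so large that $\la\mu,v'\ra$ exceeds $k$ plus the order of the pole of every $\bar\tau_{v'}\kappa_\beta$, for all $v'\in S\setminus\{v\}$. Set
\[
\mathsf K_a=\mathsf E_\mu\kappa_\beta,\qquad\text{where }\beta=a\theta^{-1}\exp\la\mu,\eta(1)-\eta(\theta)\ra.
\]
Property (a) is clear. We have $\bar\tau_{v'}\mathsf E_\mu=\mathsf E_\mu\theta^{\la\mu,v'\ra}\exp\la\mu,\eta(\theta)-\eta(1)\ra$, so $\bar\tau_{v'}\mathsf K_a/\mathsf E_\mu$ is a Laurent polynomial in $\theta$. For $v'\ne v$ it has no pole, which gives (c). For $v'=v$ it equals $(-\theta\,\bar\tau_v\kappa_0)^l(a\theta^{-1}+O(1))=a\theta^{-1}+O(1)$, which gives (b).
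\end{proof}

Write $\vec p=(\vec p\,',l)$, where $l$ is the coordinate indexed by $v$.

\begin{lem}
\label{lem:step}
There is an integer $C$ such that, for all $(\vec p\,',l)$,
\[
\rho(\vec p\,'+C,l)-\rho(\vec p\,'+C,l-1)\ge n_vq^l\,\rho(\vec p\,',l-C).
\]
\end{lem}
\begin{proof}
Take $C$ larger than the degrees in Lemma \ref{lem:kernel}. Let $f\in V(\vec p\,',l-C)$ have weight $w$, and let $a\in A_v$. Write
\[
f\big(g(u)-\psi_v(u/\zeta)\big)=\sum_ee\cdot f_e,\qquad f_e\in\C[g][\zeta^{-1}],
\]
where $e$ runs over a basis of $A_v$. The coefficients of $f_e$ are obtained from $f$ by differential operators with constant coefficients. These commute with every $\bar\tau_{v'}$, so the coefficients lie in $V(\vec p\,',l-C)$. Let $F$ be the coefficient of $\zeta^l$ in $\sum_e\mathsf K_{ae}f_e$. It has weight $w+l$, and $\deg_y\bar\tau_{v'}F\le p_{v'}+C$ for $v'\ne v$.

Up to terms of degree less than $l$ in $y$, the polynomial $\bar\tau_vF$ is the coefficient of $\zeta^l$ in $a\mathsf E_\mu\tilde f/\theta$, where
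\[
\tilde f=\sum_ee\cdot\bar\tau_vf_e=f\big(g(u)+\psi_v(yu)-\psi_v(u/\zeta)\big).
\]
Now $\tilde f$ has degree less than $l$ in $y$, and it equals $f$ at $y=1/\zeta$. So $(\tilde f-f)/\theta$ is a polynomial of degree less than $l$ in $y$, and
\[
\bar\tau_vF=af\,y^l+\text{lower terms}.
\]
Thus $F\in V(\vec p\,'+C,l)$. Taking the coefficient of $y^l$ maps $V(\vec p\,'+C,l)/V(\vec p\,'+C,l-1)$ onto a space which contains $A_v\otimes V(\vec p\,',l-C)$, and it lowers weights by $l$.
\end{proof}

\begin{lem}
\label{lem:sharp}
If $S$ lies in a facet of $\nabla$, then $\rho(\vec p)\le\exp\big(-\hbar^{-1}\sum_{v\in S}n_vq^{p_v}\big)+C\hbar^{1/2}$.
\end{lem}
\begin{proof}
We may assume that $q^{p_v}\le\hbar^{3/4}$ for all $v$. Otherwise we raise each offending $p_v$ to the first integer with this property, at which point the exponential is still $O(\hbar^{1/2})$. In this range, Lemma \ref{lem:crude} shows that a bounded change in $\vec p$ changes $\rho$ by $O(\hbar^{3/4})$. So Lemma \ref{lem:step} gives
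\[
\rho(\vec p\,',l-1)\le(1-n_vq^l)\,\rho(\vec p\,',l)+C\hbar^{3/4}q^l\qquad\text{for }l>p_v.
\]
Iterating, and using $\sum_{l>p_v}q^l\le\hbar^{-1/4}$, we obtain
\[
\rho(\vec p\,',p_v)\le\exp(-n_vq^{p_v+1}/\hbar)\,\rho(\vec p\,',\infty)+C\hbar^{1/2}.
\]
Here $\rho(\vec p\,',\infty)$ is the function $\rho$ for $S\setminus\{v\}$. Since $e^{-q\xi}=e^{-\xi}+O(\hbar)$ uniformly in $\xi\ge0$, the lemma follows by induction on $|S|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:estimate}}

For $m\in\Delta$, the points $v\in\nabla$ with $\la m,v\ra=-1$ lie in one facet of $\nabla$. By compactness there is an $\epsilon>0$ with the following property, for large $d$: if $m\in(d+C_0)\Delta$, then the $v\in\nabla\cap N$ with $d+\la m,v\ra\le\epsilon d$ lie in one facet. The remaining $v$ contribute $O(q^{\epsilon d}/\hbar)=O(\hbar)$ to $\Xi(m)$.

Let $\rho_m$ be the value of $\rho$ which appears in Lemma \ref{lem:constant}. Dropping the conditions for the remaining $v$ and applying Lemma \ref{lem:sharp}, we get $\rho_m\le e^{-\Xi(m)}+C\hbar^{1/2}$. Applying Lemma \ref{lem:crude} to the largest term of $\Xi(m)$, we get $\rho_m\le e^{-2c\,\Xi(m)}$. So $\rho_m-e^{-\Xi(m)}$ is at most the geometric mean of $C\hbar^{1/2}$ and $e^{-2c\,\Xi(m)}$. This proves the proposition.

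\section{Proof of Theorem \ref{thm:count}}
\label{sec:count}

\subsection{Polar parts}

Let $\cF_w\subset\cF$ be the part of weight $w$. Restriction to the formal completion of $\cY\setminus D$ embeds $H^0(Y,E_w(dD))$ in $\cF_w[[\varpi]][1/\varpi]$. Let $H_w$ be its intersection with $\cF_w[[\varpi]]$. This is a lattice in $H^0(Y,E_w(dD))$, and $H_w/\varpi$ embeds in $\cF_w$.

Given $f\in\cF[[\varpi]]$ and a disc $\sigma$, we can evaluate $f$ on the Taylor series of the loop $(\sigma_{m_i}/\sigma_0)_i$ at a variable point $u$. This gives an element $f\la\sigma\ra$ of the $\varpi$-adic completion of $\Lambda_Q[1/Q]$. For the universal disc $\sigma$ over $\cA_v$, we set
\[
\Pol_v(f)=\sum_{p>d}\crd\big(\text{coefficient of $u^{-p}$ in $f\la\sigma\ra$}\big)\,u^{-p}\in\big(\cF[u^{-1}]^{n_v}\big)[[\varpi]].
\]
We write $\Pol=(\Pol_v)_v$, where $v$ runs over all points of $\nabla\cap N$ with $n_v>0$, including the origin. We use the same notation for the reductions of these maps modulo $\varpi$. Three properties follow from the definitions.
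\begin{itemize}
\item[(P1)] If $f$ has weight $w$, then each coordinate of the coefficient of $u^{-p}$ in $\Pol_v(f)$ has $v$-weight $w-p$, up to a constant shift.
\item[(P2)] Modulo $\varpi$, the map $\Pol$ moves exponents by a bounded amount. If $v$ is a vertex, then $\Pol_v$ preserves them.
\item[(P3)] For $v\in\partial\nabla$, the reduction of $\crd$ modulo $\varpi$ is a test $\pi_v$. An element $f\in\cF$ has $\Pol_v(f)=0$ exactly when it passes $\pi_v$ with order $d$.
\end{itemize}
For (P3), note that putting $u=-b$ and substituting $\gamma(u+b)$ for $\gamma(u)$ turns $f\la\sigma\ra$ into $\tau_vf$.

Suppose that $v$ is a vertex. Let $\cG_v\subset\cF_w[[\varpi]]$ be the module of sections of $E_w(dD)$ over the formal completion of $\cY$ along $U_v$. It is killed by $\Pol_v$. By \eqref{eq:degree}, the kernel of $\Pol_v$ on $\cF_w$ is spanned by the $x^mf$ for which $f$ has degree at most $d+\la m,v\ra$ in the $\chi_j$. This is exactly $\cG_v/\varpi$. By induction on $j$, we get
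\begin{equation}
\label{eq:vertexlift}
\Pol_v(f)\equiv0\bmod\varpi^j\quad\Longrightarrow\quad f\in\cG_v+\varpi^j\cF_w[[\varpi]].
\end{equation}
We also see that an element of $\cF_w$ which is killed by $\Pol_v$ for every vertex $v$ has its exponents in $d\Delta$.

\begin{lem}
\label{lem:algebraic}
The module $H_w$ is killed by $\Pol_v$ for every $v\in\partial\nabla$, and it contains the kernel of $\Pol$ on $\cF_w[[\varpi]]$.
\end{lem}
\begin{proof}
Let $f\in H_w$ and $v\in\partial\nabla$. Choose a vertex $m$ of $r\Delta$ with $\la m,v\ra=-r$, so that $\sigma_m$ is a unit on discs of type $v$. For some $j$, the jet differential $\varpi^j(\sigma_0/\sigma_m)^{d/r}f$ is a polynomial over $\cO$ in the functions $\sigma_{m'}/\sigma_m$ and their derivatives. So $\varpi^ju^df\la\sigma\ra$ has no pole, and $\Pol_v(f)=0$.

Conversely, suppose that $\Pol(f)=0$. Let $U\subset\cY$ be the union of the generic fibre and the charts $U_v$. By \eqref{eq:vertexlift}, $f$ is a section of $E_w(dD)$ over the formal completion of $U$. The scheme $U$ is smooth over $\cO$, and its complement has codimension at least three in the projective $\cO$-scheme $\cY$. In this situation, Grothendieck's finiteness theorem \cite[Expos\'e VIII, Corollaire 2.3]{SGA2} implies that $H^0$ and $H^1$ of a vector bundle on $U$ are finitely generated over $\cO$. So the torsion of $H^1$ is bounded, and every formal section is algebraic. Thus $f\in H_w$.
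\end{proof}

\subsection{The upper bound}

Let $v_1,\dots,v_k$ be the points of $\partial\nabla\cap N$ with $n_v>0$. Put
\[
\xi_i(m)=n_{v_i}q^{d+\la m,v_i\ra}/\hbar,\qquad\Sigma=\sum_{m\in d\Delta\cap M}e^{-\xi_1(m)-\cdots-\xi_k(m)}.
\]
By Lemma \ref{lem:algebraic} and (P3), we can apply Proposition \ref{prop:estimate} to $\bigoplus_wH_w/\varpi$, with $v_0=0$ and $p_v=d$. This gives
\begin{equation}
\label{eq:upper}
\hbar^{-n}H(d,\hbar)\le\Sigma+O(d^n\hbar^{1/4}).
\end{equation}

\subsection{Discs which meet the boundary twice}

An element of $\cF_w$ without polar parts may fail to lift to $H_w$. The obstructions to lifting lie in the vector space
\[
\cP_w=\big\{\varpi^{-j}\Pol(f)\bmod\varpi:\ j\ge0,\ f\in\cF_w[[\varpi]],\ \Pol(f)\equiv0\bmod\varpi^j\big\},
\]
which contains $\Pol(\cF_w)$. The next lemma shows that its elements are subject to the same kind of conditions as jet differentials are.

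\begin{lem}
\label{lem:two}
Let $\Phi=(\Phi_v)_v\in\cP_w$ and $v'\in\{v_1,\dots,v_k\}$. Suppose that $\Phi_v\ne0$ has a pole of order $p$, and that $\Phi_{v'}$ has a pole of order at most $p'$, where $p'\ge d$.
\begin{itemize}
\item[(a)] The first nonzero coordinate of the coefficient of $u^{-p}$ in $\Phi_v$ passes, with order $p'+C$, a test of type $v'$ which depends only on $v$ and $v'$.
\item[(b)] If $v'$ is a vertex and $\Phi_{v'}=0$, then every exponent $m$ of $\Phi_v$ satisfies $\la m,v'\ra\ge-d-C$.
\end{itemize}
\end{lem}
\begin{proof}
Consider $\cA=\cA(Q,\gamma)$ over $\Lambda=\cF[[b]][[\varpi]]$, where $Q=u(u-b)$ and $\gamma$ is universal. As in Section \ref{subsec:one}, choose a $\Lambda$-linear map $\ell\colon\cA\to\Lambda^e$ which identifies $\cA$ modulo torsion with the free module after localizing at $(\varpi)$. Put $\Bbbk=(\Frac\cF)((b))$. Over $\Bbbk[[\varpi]]$ the two roots of $Q$ are distinct. For the type $(v,v')$, the two Taylor series in Lemma \ref{lem:glue} are
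\[
\gamma(u)(u-b)^{v'}\qquad\text{and}\qquad\gamma(u+b)(u+b)^v.
\]
Evaluation on either of these is injective on $\cF$, so the lemma applies. Thus $\ell$ identifies $\Bbbk[[\varpi]]^e$ with the product, over all types, of the algebras $\cB$ of that lemma. Let $\cM=\cB/\varpi$ for the type $(v,v')$. Let $\cM_0\subset\cM$ be the lattice over $(\Frac\cF)[[b]]$ spanned by the projection of $\cF[[b]]^e$.

Write $\Phi=\varpi^{-j}\Pol(f)\bmod\varpi$. Expand the polar part of $Q^df\la\sigma\ra$, for the universal disc over $\cA$, as
\[
\sum_{i\ge1}(\Psi_i+\Psi_i'u)\,Q^{-i},\qquad\Psi_i,\Psi_i'\in\cA.
\]
Over each $\cB$ this is the sum of its polar parts at $0$ and at $b$. These are determined by the pullbacks of components of $\Pol(f)$, so they are divisible by $\varpi^j$. Hence $\ell(\Psi_i)$ and $\ell(\Psi_i')$ lie in $\varpi^j\Lambda^e$. We divide by $\varpi^j$, reduce modulo $\varpi$ and project to $\cM$. The result is a rational function $\Psi\in\cM_0[u,1/Q]$. Its pole at $u=b$ has order at most $p'-d$. Its polar part at $u=0$ is that of $Q^d\iota(\Phi_v)$, where
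\[
\iota(f_1,\dots,f_{n_v})=(\tau_{v'}\delta_v)^{-1}\sum_l(\tau_{v'}f_l)\,e_l\in\cM.
\]
So $u^{p-d}(u-b)^{p'-d}\Psi$ is a polynomial. It lies in $\cM_0[u]$, as it is obtained from an element of $\cM_0[u]$ by exact division by a monic polynomial. It follows that
\begin{equation}
\label{eq:locality}
u^p(u-b)^{p'}\iota(\Phi_v)\in\cM_0[u]\mod u^{p-d}.
\end{equation}

(a) Let $f_l$ be the coordinate in question. We put $u=0$ in \eqref{eq:locality} and pass to the quotient $I_l/I_{l+1}$ of Lemma \ref{lem:glue}. This shows that the image of $b^{p'}\tau_{v'}f_l$ lies in a fixed lattice in the fibre of $\bar\cA_{v'}/\varpi$ at $\gamma(u+b)(u+b)^v$. In other words, $f_l$ passes with order $p'+C$ the test obtained from $\pi_{v'}$ by substituting $\gamma(u)(u+b)^v$ for $\gamma(u)$.

(b) We can take $p'=d$. Here $B_{v'}=\C$, so $\cM=\Bbbk^{n_v}$. For $f\in\C[g]$ we have
\[
(u-b)^d\,\tau_{v'}(x^mf)=x^m(-b)^{d+\la m,v'\ra}\big(f+\text{negative powers of $b$}\big).
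\]
So if $m$ is an exponent of $\Phi_v$, then $x^mb^{d+\la m,v'\ra}$ occurs in $u^p(u-b)^d\tau_{v'}\Phi_v$ modulo $u^{p-d}$. By \eqref{eq:locality}, the powers of $b$ occurring there are bounded below by a constant.
\end{proof}

\begin{lem}
\label{lem:exponents}
There is a constant $C_0$ with the following property. Let $\cP_w'\subset\cP_w$ consist of the elements with exponents in $(d+C_0)\Delta$, and let $\cF_w'\subset\cF_w$ consist of those with exponents in $d\Delta$. Then $\cP_w=\cP_w'+\Pol(\cF_w)$ and $\Pol(\cF_w')\subset\cP_w'$.
\end{lem}
\begin{proof}
The second claim follows from (P2). For the first, let $\Phi\in\cP_w$ and let $v'$ be a vertex of $\nabla$. By \eqref{eq:vertexlift}, we have $\Phi_{v'}=\Pol_{v'}(f)$ for some $f\in\cF_w$. By (P2), we may assume that the exponents of $f$ are exponents of $\Phi$. Lemma \ref{lem:two}(b) shows that the exponents of $\Phi-\Pol(f)$ satisfy $\la m,v'\ra\ge-d-C$.

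Let $f'$ be the part of $f$ with $\la m,v'\ra<-d$. By (P2) again, the exponents of $\Phi-\Pol(f')$ also satisfy $\la m,v'\ra\ge-d-C$, and they lie within a bounded distance of those of $\Phi$. We replace $\Phi$ by $\Phi-\Pol(f')$, and repeat this for each vertex in turn.
\end{proof}

\subsection{The lower bound}

\begin{lem}
\label{lem:index}
We have $\operatorname{rank}H_w\ge\dim\cF_w'-\dim\cP_w'$.
\end{lem}
\begin{proof}
For $j\ge1$, let $V^j\subset\cF_w'$ be the space of reductions of the $f\in\cF_w[[\varpi]]$ with $\Pol(f)\equiv0\bmod\varpi^j$. The solutions of this congruence modulo $\varpi^j$ form a module of finite length. By the Mittag-Leffler property, every element of $\bigcap_jV^j$ therefore lifts to the kernel of $\Pol$, which lies in $H_w$.

For each $j$, choose such elements $f$ whose reductions form a basis of $V^j/V^{j+1}$. We claim that the resulting elements $\varpi^{-j}\Pol(f)$, for all $j$ together, are linearly independent in $\cP_w/\Pol(\cF_w)$. Indeed, take a relation between them, and multiply it by $\varpi^j$ for the largest $j$ that occurs. This exhibits a nontrivial combination of our basis vectors of $V^j/V^{j+1}$ as an element of $V^{j+1}$, which is impossible. Hence
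\[
\operatorname{rank}H_w\ge\dim V^1-\dim\big(\cP_w/\Pol(\cF_w)\big).
\]
By Lemma \ref{lem:exponents}, the last dimension is at most $\dim\cP_w'-\dim\Pol(\cF_w')$. Finally, $\dim\Pol(\cF'_w)=\dim\cF_w'-\dim V^1$.
\end{proof}

It remains to bound $\cP_w'$. Order the types so that $v_1,\dots,v_k$ come first. To a nonzero $\Phi\in\cP_w'$ we attach a triple $(v,p,l)$: here $v$ is the first type with $\Phi_v\ne0$, $p>d$ is the order of the pole of $\Phi_v$, and $l$ is the index of the first nonzero coordinate of its leading coefficient. This defines a filtration of $\bigoplus_w\cP_w'$. Taking that coordinate embeds each graded piece in $\cF$. By (P1), the image is graded by $v$-weight, which equals $w-p$ up to a constant shift.

Suppose that $v=v_i$. By Lemma \ref{lem:two}(a), the image passes tests of types $v_1,\dots,v_{i-1}$ with order $d+C$, and a test of type $v_i$ with order $p+C$. We apply Proposition \ref{prop:estimate} with $v_0=v_i$, and sum over $l$ and over $p=d+j$. The resulting contribution of a point $m\in(d+C_0)\Delta$ to our bound for $(q)_\infty^n\sum_wq^w\dim\cP_w'$ is at most
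\begin{multline*}
(1+C\hbar)\sum_{j\ge1}\hbar q^j\xi_i\left(e^{-\xi_1-\cdots-\xi_{i-1}-q^j\xi_i}+C\hbar^{1/4}e^{-cq^j\xi_i}\right)\\
\le e^{-\xi_1-\cdots-\xi_{i-1}}\left(1-e^{-\xi_i}\right)+C\hbar^{1/4},
\end{multline*}
where we compared the sum with an integral over $[0,\xi_i]$.

Suppose instead that $v$ is interior to $\nabla$. Then $d+\la m,v\ra\ge\epsilon d$ for some $\epsilon>0$. Without using any tests, the contribution of $m$ is $O(q^{\epsilon d}/\hbar)=O(\hbar)$.

The sum over $i$ telescopes, so
\[
(q)_\infty^n\sum_wq^w\dim\cP_w'\le\sum_{m\in(d+C_0)\Delta\cap M}\left(1-e^{-\xi_1(m)-\cdots-\xi_k(m)}+C\hbar^{1/4}\right).
\]
On the other hand, $(q)_\infty^n\sum_wq^w\dim\cF_w'$ is the number of lattice points of $d\Delta$. There are only $O(d^{n-1})$ further lattice points in $(d+C_0)\Delta$. Lemma \ref{lem:index} therefore gives
\begin{equation}
\label{eq:lower}
\hbar^{-n}H(d,\hbar)\ge\Sigma-O(d^n\hbar^{1/4}).
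\end{equation}

\subsection{End of the proof}

By \eqref{eq:regime} we have $(d\hbar)^n\hbar^{1/4}\to0$. So \eqref{eq:upper} and \eqref{eq:lower} show that $H(d,\hbar)=\hbar^n\Sigma+o(1)$. For $m\in d\Delta$ we have $\sum_i\xi_i(m)=sW_\cY(q^m)+O(\hbar)$, since the interior terms are negligible. Hence, up to $o(1)$, the quantity $\hbar^n\Sigma$ is a Riemann sum with mesh $\hbar$, over the polytope $d\hbar\cdot\Delta$, for the function
\[
M_\R\to\R,\qquad\mu\mapsto\exp\Big(-s\sum_{v\ne0}n_ve^{-\la\mu,v\ra}\Big).
\]
Because $n_v\ge0$, the gradient of this function is bounded independently of $s$. So the Riemann sum differs from the integral by $O(\hbar(d\hbar)^n)$. Outside the polytope, some vertex $v$ has $se^{-\la\mu,v\ra}\ge\hbar^{-1}e^{c\operatorname{dist}(\mu,d\hbar\Delta)}$, so the integral over the complement tends to zero. This completes the proof of Theorem \ref{thm:count}.

\section{Proof of Theorem \ref{thm:RR}}
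\label{sec:RR}

\subsection{The Euler characteristic}

The bundle $E_w$ has a filtration whose graded pieces are the bundles
\begin{equation}
\label{eq:graded}
\bigotimes_{j\ge1}\operatorname{Sym}^{a_j}\Omega^1_Y\qquad\text{with }\sum_jja_j=w
\end{equation}
(see \cite{GG}). We apply Riemann--Roch, and absorb the factor $\hbar^n$ by rescaling the Chern roots. This gives
\[
\hbar^n(q)_\infty^n\sum_wq^w\chi\left(E_w\otimes K_Y^{-d}\right)=\int_Y\Big(\frac{1-q}{q^d}\Big)^{c_1}\prod_{i=1}^n\Gamma_q(1+\delta_i)\,\frac{\hbar\delta_i}{1-e^{-\hbar\delta_i}},
\]
where
\[
\Gamma_q(1+\delta)=\prod_{j\ge1}\Big(\frac{1-q^{j+1}}{1-q^j}\Big)^\delta\frac{1-q^j}{1-q^{j+\delta}}.
\]
Put $\phi(x)=\log((1-e^{-x})/x)$. Comparing with Euler's product for $\Gamma(1+\delta)$, we find that
\[
\log\frac{\Gamma_q(1+\delta)}{\Gamma(1+\delta)}=\sum_{j\ge1}\Big(\delta\,\phi(\hbar(j+1))+(1-\delta)\,\phi(\hbar j)-\phi(\hbar(j+\delta))\Big).
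\]
Since $\phi''(x)=O(1/(1+|x|^2))$ near the positive real axis, this is $O(\hbar)$ uniformly for $|\delta|\le1/2$. So the Euler characteristic above equals
\[
\int_Ys^{-c_1}\cdot\hGamma_Y+O(\hbar|\log s|^n),
\]
and the error tends to zero.

\subsection{Higher cohomology}

Consider a bundle \eqref{eq:graded}, and put $a=\sum_ja_j$. It is a sum of Schur functors of $\Omega_Y^1$ of degree $a$, and the number of summands is at most its rank. Each summand has the same cohomology as a line bundle on the flag bundle of $\Omega^1_Y$, and this line bundle becomes nef when twisted by $K_Y^{-Ca}$. The anticanonical bundle of the flag bundle becomes ample when twisted by $K_Y^{-C}$. By the Kodaira vanishing theorem, the twist of \eqref{eq:graded} by $K_Y^{-d}$ therefore has no higher cohomology unless $a\ge cd$.

If $a\ge cd$, each twisted line bundle is a product of powers of finitely many fixed line bundles, with exponents $O(a)$. So the dimension of its cohomology is at most
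\[
Ca^C\le C\hbar^{-C}q^{-a/4}\le C\hbar^{-C}q^{cd/4}q^{-a/2}.
\]
The total contribution of higher cohomology is then bounded by
\[
C\hbar^{-C}q^{cd/4}\prod_{j\ge1}\Big(\frac{1-q^j}{1-q^{j-1/2}}\Big)^n\le\frac{C\hbar^{-C}q^{cd/4}}{(1-q^{1/2})^n},
\]
which tends to zero. This proves Theorem \ref{thm:RR}.

\section{Periods of positive mirrors}
\label{sec:periods}

Let $W$ be a positive mirror of $Y$, and let $I_W(s)$ be the integral in Conjecture \ref{conje:Fano}. On $(\R_+)^n$, the function $W$ is proper and strictly convex in $\log z$. So it has a single critical point $z_*$, which is a nondegenerate minimum. Put $W_*=W(z_*)$. For $y>W_*$, let $\Pi(y)$ be the integral of $\Omega_t$ over $C_t^+$ at $t=1/y$. This is a positive real-analytic function, and
\begin{equation}
\label{eq:Laplace}
I_W(s)=\int_{W_*}^\infty e^{-sy}\,\Pi(y)\,\frac{dy}y.
\end{equation}

\subsection{Independence of the mirror}

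\begin{lem}
\label{lem:independent}
The function $I_W$ is the same for all positive mirrors $W$ of $Y$.
\end{lem}
\begin{proof}
Laplace's method gives an asymptotic expansion
\begin{equation}
\label{eq:saddle}
I_W(s)\sim e^{-sW_*}s^{-n/2}\sum_{j\ge0}\beta_js^{-j}\qquad\text{as }s\to+\infty,
\end{equation}
with $\beta_0\ne0$. The quantum period $\sum_kG_ks^k$ is the average of $e^{sW}$ over the compact torus through $z_*$. On this torus we have $\operatorname{Re}W\le W_*$. Equality holds exactly on the orbit of $z_*$ under the finite group on which all monomials of $W$ equal one. So the same method shows that
\[
\sum_kG_ks^k\sim\text{const}\cdot e^{sW_*}s^{-n/2}\sum_{j\ge0}\beta_j(-s)^{-j}.
\]
Thus the quantum period determines $W_*$, and it determines the $\beta_j$ up to a common factor.

By the Morse lemma, $\Pi(y)/y$ is the product of $(y-W_*)^{n/2-1}$ and a convergent power series in $y-W_*$. By Watson's lemma, this series is determined by the $\beta_j$. So $\Pi$, and hence $I_W$, is determined up to a constant factor. Condition (ii) fixes this factor, because $I_W(s)/(-\log s)^n$ tends to the volume of the dual of the Newton polytope as $s\to+0$.
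\end{proof}

\subsection{Proofs of Theorems \ref{thm:Fano} and \ref{thm:CY}}

The Gauss--Manin connection of the family $Z_t$ has a regular singularity with quasi-unipotent monodromy at $t=0$ (see Deligne \cite{Deligne}). So a period of $\Omega_t$ is a finite sum of terms $t^\alpha(\log t)^j$ times holomorphic functions, with $\alpha\in\Q$. The volume of $\{W\le y\}$ is $O((\log y)^n)$, so the period of $C_t^+$ involves no negative powers of $t$. There is therefore a polynomial $R$ such that
\begin{equation}
\label{eq:R}
\Pi(1/t)=R(-\log t)+O(t^\epsilon),
\end{equation}
and this remains true after analytic continuation to any fixed sector. We may assume that $\epsilon<1$. Put $L=-\log s$. From \eqref{eq:Laplace} we get
\[
\frac{dI_W}{dL}=\int_0^\infty e^{-y}R(L+\log y)\,dy+O(s^\epsilon)=\Gamma\Big(1+\frac d{dL}\Big)R(L)+O(s^\epsilon).
\]
Hence $I_W(s)=\widetilde R(L)+O(s^\epsilon)$, for a polynomial $\widetilde R$ with $\widetilde R'=\Gamma(1+d/dL)R$.

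By Theorem \ref{thm:mirror} and Lemma \ref{lem:independent}, we have $I_W=I_{W_\cY}$. Theorems \ref{thm:count} and \ref{thm:RR} show that the polynomial $\widetilde R(L)-\int_Ye^{Lc_1}\hGamma_Y$ tends to zero along a sequence $L\to\infty$. So it vanishes, and Theorem \ref{thm:Fano} is proved.

Since $X$ is anticanonical, $\hGamma_X$ is the restriction of $\hGamma_Y/\Gamma(1+c_1)$. Therefore
\[
R(L)=\int_Yc_1\,e^{Lc_1}\frac{\hGamma_Y}{\Gamma(1+c_1)}=\int_Xe^{L\omega}\cdot\hGamma_X.
\]
Continuing \eqref{eq:R} from $t$ to $e^{2\pi\iu\nu}t$ proves Theorem \ref{thm:CY}.

\subsection{Instanton corrections}

Let $J(s)=\sum_{k\ge0}J_ks^{k-c_1}$ be the $J$-function of $Y$ in the anticanonical direction. Here $J_0=1$, and $J_k\in H^*(Y)$ is defined for $k\ge1$ by
\[
\int_YJ_k\cdot\phi=\sum_{c_1\cdot\beta=k}\Big\la\frac{\phi}{1+\psi}\Big\ra_{0,1,\beta}\qquad\text{for all }\phi\in H^*(Y).
\]

\begin{prop}
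\label{prop:exact}
In the situation of Theorem \ref{thm:Fano}, suppose that every $J_k$ is a polynomial in $c_1$, as happens if the even Betti numbers of $Y$ are all one. Then $I_W(s)=\int_YJ(s)\cdot\hGamma_Y$ for all $s>0$.
\end{prop}
\begin{proof}
The components of $J(s)$ are the pairings of the unit class with the flat sections of the dual quantum connection \cite{Givental:equivariant}. So they span the solutions of the minimal operator $\mathcal D\in\C[s,d/ds]$ which annihilates the unit class. The component in $H^0(Y)$ is $\sum_kG_k(-s)^k$. By the proof of Lemma \ref{lem:independent}, $\mathcal D$ therefore annihilates the formal series \eqref{eq:saddle}.

By \eqref{eq:Laplace}, for large $j$ the function $s^{-j}\mathcal DI_W$ is the Laplace transform of a real-analytic function on $(W_*,\infty)$ with a convergent Puiseux expansion at $W_*$. That expansion must vanish, so $\mathcal DI_W=0$. Hence $I_W(s)=\int_YJ(s)\cdot A$ for some class $A$. By Theorem \ref{thm:Fano}, the classes $A$ and $\hGamma_Y$ have the same pairing with every power of $c_1$, and the proposition follows.
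\end{proof}

\end{document}
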